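# Parametric exponential integrals of subanalytic functions are o-minimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all parametric integrals $\int g(x,y)e^{-f(x,y)}\,dy$, with $f$ globally subanalytic and $g$ power-constructible, are definable in a single o-minimal structure. No summability or nondegeneracy is assumed, and the numbers of variables and parameters are arbitrary.

## 1. Introduction

"Subanalytic" means globally subanalytic. A function is *power-constructible* if it is a real polynomial in functions $h^\alpha$ ($\alpha\in\mathbb R$) and $\log h$, with $h$ positive and subanalytic.

**Theorem 1.** *There is an o-minimal expansion $\mathbb R_{\rm Lap}$ of $\mathbb R_{\rm an,exp}$ with the following property. Let $f$ be subanalytic and $g$ power-constructible on $\mathbb R^m\times\mathbb R^n$. Then some function definable in $\mathbb R_{\rm Lap}$ equals*
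$$I(x)=\int_{\mathbb R^n}g(x,y)\,e^{-f(x,y)}\,dy$$
*at every $x$ where the integral converges absolutely. If $g$ is subanalytic or nonnegative, the set of such $x$ is definable.*

**Previous results.**

- For $f=0$, the integral is definable in $\mathbb R_{\rm an,exp}$. This is due to Lion–Rolin, Comte–Lion–Rolin [CLR], Cluckers–Miller [CM] and Cluckers–Comte–Rolin–Servi [CCRS].
- For imaginary phases, [CCMRS] and Cluckers–Comte–Servi [CCS] construct classes stable under integration and find their power-logarithmic asymptotics. Our integrals with $f\ge0$ belong to the class $\mathcal C^{\mathbb C,\mathcal F}$ of [CCS]. Its authors remark (§7.1) that exponentially small terms seem to require new tools.
- Kaiser and Ruppert [KR] single out the integrals $I$ as the next case of van den Dries's question on integration in o-minimal structures. For Gaussian measures they prove definability in dimension one. In higher dimension they treat a fixed set, obtaining definability away from variance zero and an asymptotic expansion at zero.
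- Special cases lie in Pfaffian closures [Sp] or in the structure of multisummable series [DS]. Individual exponential periods are related to o-minimality in [CHH]. Douglas, Grimm and Schlechter [DGS] point out that the definability theorems for periods do not cover the exponential integrals of even the simplest field theories.

By Theorem 1, the following are now definable jointly in all their arguments:

1. Gaussian measures of subanalytic families of sets, in every dimension.
2. Real exponential periods in semialgebraic families. An example is $\int e^{-P}$ as a function of the coefficients of a polynomial $P$.
3. The functions $\int_0^1\varphi(c,u)e^{-bu}du$ for every restricted analytic $\varphi$. Thus every real Gevrey-1 series, summable or not, is the asymptotic expansion of a definable function.

Consequently, systems of equations and inequalities built from these functions by arbitrary composition have boundedly many connected components, uniformly in parameters. The bounds are not effective. We do not treat arbitrary $\mathbb R_{\rm an,exp}$-definable integrands.

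**Method.** On the real axis, an exponentially small term may be hidden behind a nonsummable series. Near the imaginary direction it becomes visible. We expand there, one scale at a time, and return to the real axis by the maximum principle (§§3–5). We then show that such expansions survive the solution of equations (§6) and conclude by blowing up (§§7–8).

Cochains and Phragmén–Lindelöf arguments of this kind originate in work of Ilyashenko [Il] and Écalle [Ec]. A parametric separation of expansions on nested domains is the method announced in [OAI] for limit cycles, and it influenced the plan here. No result of these three works is used. Section 7 adapts Hironaka's maximal contact argument.

## 2. Reduction to a finiteness theorem

We use three known results.

**(A)** [CCRS, Theorem 2.4]. A parametric integral of a power-constructible function agrees, where it converges absolutely, with a power-constructible function.

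**(B)** Preparation ([LR]; [CCRS, §4]). Let $G(x,u)$ be power-constructible, with $u\in\mathbb R$. There is a subanalytic cell decomposition such that each cell with open fibres has a subanalytic centre $\theta(x)$, with $u-\theta$ of constant sign. Put $U=|u-\theta|$. On such a cell, either $U<1$, or $U$ ranges over $(a(x),b(x))$ with $1\le a<b\le\infty$ and $G$ is a finite sum of terms
$$G_0(x)\,U^\rho(\log U)^\nu\,\Psi\big(c(x),(a/U)^{1/d},(U/b)^{1/d}\big).$$
Here $G_0$ is power-constructible, $c$ is subanalytic with values in a unit cube, and $\Psi$ is a real power series converging near the closed unit polydisc.

**(C)** Lion's theorem [Li]. Let $\mathcal F_n$ ($n\ge1$) be algebras of real analytic functions on $\mathbb R^n$ that contain the polynomials. Assume they are closed under partial derivatives, reciprocals of nowhere vanishing elements, and composition with affine maps. Suppose that every fibre of every map $F\in(\mathcal F_n)^n$ has only finitely many points where $dF$ is invertible. Then these algebras generate an o-minimal structure.

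Let $\Phi$ denote any real power series converging near a closed unit polydisc. The *basic functions* are $\exp$, the $\Phi$ on the unit cube, and
$$J(c,a,b)=\int_a^b u^\rho(\log u)^\nu\,\Phi(c,a/u)\,e^{\sigma u}du\qquad(1\le a\le b),$$
$$K(c,b)=\int_0^b u^\rho(\log u)^\nu\,\Phi(c,u/b)\,e^{\sigma u}du\qquad(b\ge1,\ \rho>-1).$$
Here $c$ lies in the unit cube, $\rho\in\mathbb R$, $\nu\in\mathbb N$ and $\sigma=\pm1$. Each basic function is analytic near its closed domain.

**Theorem 2.** *Let $V\subset\mathbb R^N$ be defined by finitely many polynomial equations and equations $X_i=\varphi(X_{j_1},\dots,X_{j_p})$ with $\varphi$ basic. Assume that the polynomial equations force the arguments of each $\varphi$ into its domain. Then $V$ has finitely many connected components.*

*Proof of Theorem 1 from Theorem 2.* Generate $\mathcal F_n$ from the polynomials by the following operations: sums, products, reciprocals of nowhere vanishing functions, logarithms of positive functions, and substitution into basic functions of tuples with values in their domains. Differentiating $J$ and $K$ shows that $\mathcal F_n$ is closed under derivatives.

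Introduce a variable for each subterm, and write the domain inequalities as equations with slack variables. This presents every fibre in (C) as a projection of a set $V$. Such a fibre therefore has finitely many isolated points. By (C), the basic functions generate an o-minimal structure $\mathbb R_{\rm Lap}$, which expands $\mathbb R_{\rm an,exp}$.

Restrict the integral $I$ to the set where $|y|,|f|\le R$ and where the positive subanalytic functions occurring in $g$ lie in $[1/R,R]$. It suffices to prove that this truncation is definable in $(x,R)$. Both assertions then follow by letting $R\to\infty$, applied to $g$ and $|g|$ respectively.

After a subanalytic partition, on each piece either $f$ is independent of $y$, or $f$ can replace one $y_i$ as a coordinate. By Fubini and (A), it remains to treat $\int G(x,u)e^{-u}du$, where $G$ is power-constructible and $G(x,\cdot)$ is integrable with bounded support.

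Apply (B). Where $U<1$, the function $e^{\theta-u}$ is subanalytic, and (A) applies. On the other cells, split the series as
$$\Psi(c,\xi,\zeta)=\Psi_1(c,\xi\zeta,\xi)+\Psi_2(c,\xi\zeta,\zeta).$$
Treat $\xi\zeta=(a/b)^{1/d}$ as a parameter, and sort the exponents of the last variable modulo $d$. Then $\Psi_1$ gives functions $J$. So does any finite initial part of $\Psi_2$. After removing a long enough initial part, the rest has $\rho>-1$, and $\int_a^b=\int_0^b-\int_0^a$ gives two functions $K$. ∎

Fix $V$, an ultrapower ${}^*\mathbb R$, and a point $X^*\in{}^*V$. We shall prove:

> **(∗)** $X^*\in{}^*C$ for some connected set $C\subset V$.

This implies Theorem 2, because otherwise $X^*$ could be represented by points in distinct components of $V$. Replacing $V$ by $V\times\mathbb R$, we assume that some coordinate of $X^*$ is infinite.

## 3. Levels and scales

### 3.1. Levels

A finite-dimensional real subspace of ${}^*\mathbb R$ has, modulo finite elements, a basis of positive infinite elements with infinite successive ratios. Such a basis extends to one for any larger finite-dimensional subspace. Both facts follow by repeatedly subtracting real multiples of elements of the same order of magnitude.

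Take such a basis for the span of the $X_j^*$. Adjoin the logarithms of its elements and extend the basis. Then do this once more. We obtain *levels* $y_1^*\ll\dots\ll y_r^*$. Those added in the last round are *free* and the others are *tied*. At our point,
$$\log y_l=L_l(y_1,\dots,y_{l-1})+x_l\quad(l\text{ tied}),\qquad X_j=A_j(y)+x'_j,\tag{1}$$
where $L_l,A_j$ are real affine forms and $x_l,x_j'$ are infinitesimal. The $A_j$ involve only tied levels $l$ for which $L_l$ also involves only tied levels.

Let $Y$ list the free levels, which include $y_1$. Let $x$ list all the $x_l$ and $x'_j$. We read (1) as defining the tied levels and $X$ as functions of $(Y,x)$. Further free levels and further variables $x$, not occurring in (1), are allowed.

A *monomial* is a function $e^{\lambda\cdot y}$ with $\lambda\in\mathbb R^r$. Its *level* is the largest $i$ with $\lambda_i\ne0$. It is *small* if this $\lambda_i$ is negative. We write $\mu\prec\mu'$ if $\mu/\mu'$ is small. Put $q_k=e^{-y_k}$.

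### 3.2. A family of curves through the point

Introduce a variable $t=y_0$. Put $\Lambda_i=\log y_i$, and call $g_i=\Lambda_i-\Lambda_{i-1}$ the *gaps*. An *index* is a number $\alpha=m+\epsilon$ with $m\in\mathbb N$ and $0\le\epsilon\le\frac12$. Put $\Lambda_\alpha=\Lambda_m+\epsilon g_{m+1}$ and $y_\alpha=e^{\Lambda_\alpha}$.

For tied $l$, let $l'$ be the preceding tied level, with $l'=0$ and $L_0=0$ if there is none. Let $\lambda y_j$ be the highest term of $L_l-L_{l'}$, so that $\lambda>0$ and $j<l$. The integers $i$ with $\max(j,l')<i\le l$ form the *block* of $l$. By (1), the sum of the gaps in this block is prescribed. It is $\lambda y_j$ plus an affine function of $x$ and of lower levels, minus $\Lambda_j$ if $j>l'$.

A *scale* assigns to each gap one of the following formulas.

- (a) Outside the blocks, $g_i=st$ with $s\ge1$.
- (b) In a block, $g_i=y_\alpha$ with $\alpha\in[m,m+\frac12]$, for a fixed integer $m<j$.
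- (c) In a block, $g_i=y_{m+1/2}+sy_{m+1}$ with $0\le s\le C$, for a fixed integer $m<j$.
- (d) Exactly one gap in each block is the remainder of the prescribed sum.

In each block, the coefficients $s$ of type (c) with $m+1=j$ must sum to at most $\lambda-\delta$, for a fixed $\delta>0$. Thus $y_j$ has coefficient at least $\delta$ in (d). From now on $s$ denotes the list of all the parameters in (a)–(c). It ranges over a convex set.

These formulas determine the free $\Lambda_i$. We work upwards outside the blocks and below the gap (d), and downwards from $\Lambda_l$ above that gap. Finally, we add a new variable $v_i$ to each free $\Lambda_i$. All levels are now functions of $(t,x,v,s)$, and $v\mapsto Y$ is triangular.

Some scale passes through our point, with $v^*=0$. To see this, choose an infinite $t^*$ below $\Lambda_1^*/2$ and below all $g_i^*$ with $i\ge2$. Use (d) for the largest gap of each block. Every other gap in the block lies between $t^*$ and a finite multiple of $y_j^*$, so it has the form (b) or (c). Fix such a scale.

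### 3.3. Complex domains

Put $\theta_\alpha=\operatorname{Im}\Lambda_\alpha$, $\Delta_i=\operatorname{Im}g_i$ and
$$\kappa=-\operatorname{Im}t^{-1/2}\sim\tfrac12\theta_0|t|^{-1/2}.$$
The *base* $D_0$ consists of the points $(t,x,v,s)$ with $s$ real,
$$\operatorname{Re}t\ge T,\qquad|\operatorname{Im}t|\le2,\qquad|\operatorname{Im}x|,|\operatorname{Im}v|\le A|\kappa|,$$
and $\operatorname{Re}(x,v)$ in a fixed open box. Put
$$D_k=D_{k-1}\cap\{|\theta_k|\le\pi/2-|\kappa|/A\}.$$

**Convention.** An estimate holds if, for every $A$ and every compact part of the box, it holds for large $T$, uniformly in $s$. The symbol $o(\cdot)$ refers to $\operatorname{Re}t\to\infty$. The letters $C,\delta$ denote positive constants, which may change from line to line. We state estimates for $\operatorname{Im}t>0$ and obtain the lower half by reflection.

Let $\alpha(i)$ be $0$, $\alpha$, $m+\frac12$, $j$ in cases (a), (b), (c), (d) respectively. Call $F$ *negligible against* $G$ if $F/G=o(1)$ and $\operatorname{Im}(F/G)=o(\kappa)$. Adding such an $F$ to $G$ changes its argument by $o(\kappa)$.

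**Lemma 3.** *The following hold on $D_k$.*

1. *Suppose the formula for $g_i$ involves only indices $\le k$, as it does for $i\le k+1$. Then*
$$|g_i|\gtrsim|y_{\alpha(i)}|,\quad\operatorname{Re}g_i\gtrsim|t|,\quad\arg g_i\asymp\theta_{\alpha(i)},\quad\arg g_i\le\theta_k+o(\kappa).$$
2. *For each index $\alpha\le k$ there is a holomorphic $\Pi_\alpha$ with $\theta_\alpha\asymp\theta_0|\Pi_\alpha|$, $\ 1\lesssim|\Pi_\alpha|\lesssim|\Lambda_\alpha|^C$ and $|\arg\Pi_\alpha|\lesssim\theta_\alpha$. For $i$ as in (1), $\log\Pi_{\alpha(i)}$ is negligible against $g_i$.*
3. *For $1\le i\le k$, we have $\Delta_i\gtrsim|t|\theta_0$ and $\Delta_i=o(\kappa|y_i/y_{i-1}|^{1/2})$.*
4. *For $1\le i\le k$, each $y_\beta$ with $\beta<i$ is negligible against $y_i$. Also $\operatorname{Re}y_{i-1}=o(\operatorname{Re}y_i)$ and $\operatorname{Re}y_i\gtrsim|y_i||\Lambda_i|^{-C}$. Where $\theta_i\ge\pi/4$, we have $\kappa\gtrsim|\Lambda_i|^{-C}$.*
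5. *Each derivative of $\Lambda_i$, $i\le k$, is $O(|\Lambda_i|^C)$. Each derivative of $g_{k+1}$ is $O(|g_{k+1}||\Lambda_k|^C)$.*
6. *Given $C$ and a large $T$, there is $T'$ with the following property. Let $u,u'\in D_k$ have the same $s$, with $\operatorname{Re}t(u)\ge T'$ and $\operatorname{Re}t(u')=T$. Then $|g_i(u)|\ge C|g_i(u')|$ for $i\le k+1$, and $|y_k(u)|\ge|y_k(u')|^C$.*

*Proof.* We use induction on $k$. On $D_k$, the $\Delta_i$ with $i\le k$ are bounded. Hence $\arg g_i=o(1)$ and $|g_i|\sim\log|y_i/y_{i-1}|$. The induction hypothesis gives
$$|t|\theta_0\lesssim\Delta_i\asymp\theta_0|g_i\Pi_{\alpha(i)}|\lesssim\theta_0|g_i|^2,$$
which proves part 3.

Write $\Lambda_\alpha=\Lambda_0+\sum c_ig_i$ and set $\Pi_\alpha=1+\sum c_ig_i\Pi_{\alpha(i)}$. The summands have arguments that are $o(1)$ and $O(\theta_\alpha)$, so there is no cancellation. This gives the estimates on $\Pi_\alpha$.

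For an index $\beta<i$, we have $y_\beta/y_i=\exp(-\sum c'_mg_m)$ with all nonzero $c'_m$ in $[\frac12,1]$. So part 3 shows that $y_\beta$ is negligible against $y_i$. If $\theta_\alpha\ge\pi/4$, then $\kappa\gtrsim\theta_0^{3/2}\gtrsim|\Lambda_\alpha|^{-C}$. Since $\cos\theta_\alpha\gtrsim\kappa$, part 4 follows, as does $\operatorname{Re}y_\alpha\gtrsim|t|$.

The main term $G$ of a gap is $st$, $y_\alpha$, $y_{m+1/2}+sy_{m+1}$, or a positive multiple of $y_j$. It satisfies the estimates in part 1; in case (c), use $\theta_{m+1}\le2\theta_{m+1/2}$. The lower $y_\beta$ occurring in (d) are negligible by part 4. Put $\alpha=\alpha(i)$. Every other term $F$ of the gap, and also $F=\log\Pi_\alpha$, satisfies $|F|\lesssim|\Lambda_\alpha|$ and $|\operatorname{Im}F|\lesssim\theta_\alpha$. Since $|y_\alpha|\ge|t|$,
$$|\operatorname{Im}(F/G)|\lesssim\theta_0|\Lambda_\alpha|^{C}/|y_\alpha|=o(\kappa).$$
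This completes parts 1 and 2. Part 5 follows by differentiating the formulas.

For part 6, suppose the lower gaps and $\log|t|$ each grow by a factor $C$. Then each $|y_\alpha|$ grows at least to its $C$-th power. Now use the main terms above. ∎

Part 1 has a further consequence. Suppose $l>k$ is tied and $L_l$ involves only $y_1,\dots,y_k$. Then $g_{k+1},\dots,g_l$ lie in blocks with $j\le k$, and so
$$|y_l|\ge|y_{k+1}|\quad\text{on }D_k.\tag{2}$$

## 4. Tame functions

Define *bands* and *layers* by
$$B_k=D_k\cap\{\theta_k\ge\tfrac\pi2-\eta\theta_0\},\qquad U_r=D_r,\qquad U_k=D_k\cap\{\theta_{k+1}\ge\tfrac\pi2-\eta\theta_0\}\quad(k<r).$$
An estimate on these sets is required to hold for all sufficiently small $\eta>0$. The constants, $T$ and $\eta$ may depend on the order of a derivative or of an expansion.

The layers and their mirror images cover the base, and the real points lie in $U_r$. We have $U_k\cap U_{k-1}=B_k$. Since $\Delta_{k+1}\gg\theta_0$, the band $B_k$ misses $D_{k+1}$.

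A quantity is *small on $B_k$* if it is $O(q_k^\delta)$. It is *flat on $B_k$* if it is $O(q_k^N)$ for every $N$. By Lemma 3(4), a small quantity remains small after multiplication by fixed powers of $y_k$, $1/\kappa$ and $1/q_{k-1}$. Since $\operatorname{Re}y_k\le\eta\theta_0|y_k|$ on $B_k$,
$$\exp(-\delta\theta_0|y_k|)\ \text{ is flat on }B_k.\tag{3}$$

A smooth function $f$ on $U_k$ is *regular* if every derivative of $f$ is $O(q_k^{-C})$ and every derivative of $\bar\partial f$ is $O(e^{-\delta|y_{k+1}|})$. This includes the derivatives of order zero. On $U_r$ we require $\bar\partial f=0$. On $U_0$ we require $f$ to be an analytic function of the small variables ($x$, or $z$ below) alone. A function is *real* if it commutes with complex conjugation.

### 4.1. Charts

We shall eliminate some of the variables $x$ by solving equations. The result is a *chart*. Its base is defined like $D_0$, with points $u=(t,z,v,s)$, where $z$ is a subtuple of $x$.

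A chart has a real map $x=\widetilde Z(u)$ into the original base, by which we pull back the sets $D_k,B_k,U_k$. On each $U_k$ it has a map $x=Z_k(u)$, through which the levels become functions on $U_k$. The map $Z_k$ equals $\widetilde Z$ outside a band $B_k$, and the difference is small on that band. All these maps have bounded first derivatives, and $Z_r$ is real. The auxiliary map $\widetilde Z$ may depend on $A$; changing it by small amounts on the bands only changes $A$ and $\eta$.

We require two properties, of which the first is:

**(H1)** $Z_k$ is regular, and $Z_k-Z_{k-1}$ is small on $B_k$ with all derivatives. Replacing $v_i$ by $y_i$, for the free $i\le k$, is a regular local change of coordinates on $U_k$ with regular inverse.

Thus, near a point of $B_k$, the layers $U_k$ and $U_{k-1}$ cover a common ball of radius $|q_k|^\delta$ in $(Y,z)$-space. Expansions will compare functions at the same $(Y,z)$. The derivatives $\partial/\partial z_i$ and $\partial/\partial Y_i$ refer to these coordinates.

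Let $\mathcal T_0$ consist of the analytic functions of $z$ on the box. An element of $\mathcal T_k$ is a regular function $f$ on $U_k$, locally a function of $(Y_{\le k},z)$, together with an expansion
$$f\sim\sum_{\gamma\in\mathbb R}f_\gamma\,q_k^\gamma,\qquad f_\gamma\in\mathcal T_{k-1}.$$
This means that, for each $N$, only finitely many $\gamma\le N$ occur, and every derivative of $f-\sum_{\gamma\le N}f_\gamma q_k^\gamma$ is $O(q_k^N)$ on $B_k$. If $k$ is tied, $q_k$ on the right is computed on $U_{k-1}$.

A *tame function* is a real element of $\mathcal T_r$. A *$k$-cochain* is a list $(f_r,\dots,f_k)$ with $f_j\in\mathcal T_j$ and $f_r$ real, such that for $j>k$ the expansion of $f_j$ is $f_{j-1}$ plus positive powers of $q_j$. The second property of a chart is:

**(H2)** For tied $k$, we have $y_k\in\mathcal T_{k-1}$. For all $k$ and $\gamma$, the functions $q_k^\gamma$ on $U_r,\dots,U_k$ form a $k$-cochain. The expansion of its last member is $q_k^\gamma$ plus higher powers.

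By (H2), the $\mathcal T_k$ and the $k$-cochains form rings closed under $\partial/\partial z_i$ and $\partial/\partial Y_i$. Call $0\in\mathcal T_0$ *null*, and call an element of $\mathcal T_k$ null if all its coefficients are null. The null elements form a differential ideal.

The *ambient chart*, in which $z=x$, satisfies (H1) by Lemma 3(5) and satisfies (H2) trivially. Every other chart will come from Proposition 8.

### 4.2. The basic functions are tame

**Proposition 4.** *On a sufficiently small box, the functions defining $V$ are tame in the ambient chart.*

*Proof.* Monomials and analytic functions of $x$ are tame. By (1), this covers the tied levels, the $X_j$, the $e^{X_j}$ and the functions $\Phi$. It remains to treat $J$ and $K$.

A *symbol of level $k$* is a function $S(x,m_1,\dots,m_p)$, where the $m_i$ are small monomials of level at most $k$ and $S$ is smooth near $m=0$. We require one of two conditions:

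- $S$ is holomorphic; or
- $m_1$ is proportional to $e^{-L_l}$ for some tied $l>k$, and all derivatives of $\bar\partial S$ are $O(e^{-\delta/|m_1|})$.

By (2), a symbol is regular on $U_k$. Taylor expansion in those $m_i$ that have level $k$ gives an expansion on $B_k$. Its coefficients are sums of symbols of level $k-1$ times monomials, and the terms containing some $\bar m_i$ are flat. By induction, symbols of level $k$ belong to $\mathcal T_k$.

Let $\psi$ be holomorphic. Let $\chi$ be a cutoff with sufficiently small support that equals $1$ near $0$. For $\rho>-1$, consider
$$S(c,\zeta)=\int_0^\infty\chi(|\zeta|u)\,\psi(c,\zeta u)\,u^\rho(\log u)^\nu e^{-u}\,du.\tag{4}$$
Derivatives falling on $\chi$ are supported where $u\gtrsim1/|\zeta|$. Hence $S$ is smooth near $\zeta=0$, and all derivatives of $\bar\partial S$ are $O(e^{-\delta/|\zeta|})$.

If $b^*$ is finite, $J$ and $K$ are analytic functions of $x$. Otherwise $b$ is a positive multiple of a tied level $y_l$, plus negligible terms. Then $1/b$ and $a/b$ are holomorphic symbols of level $l-1$. The functions $b^\rho$ and $\log b$ lie in $\mathcal T_{l-1}$; for $\log b$, recall that $L_l$ involves only tied levels. Finally, $e^{\sigma b}$ is a monomial times an analytic function of $x$.

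Integrating along the segments $[a,b]$ and $[0,b]$ shows that $J$ and $K$ are holomorphic on $D_l$, with derivatives $O(q_l^{-C})$. The first segment stays in $|u|\ge(1-o(1))|a|$, where the integrand is holomorphic. On the bands $B_k$ with $k>l$ we use the one-term expansion.

On $B_l$ we have $\arg b=\pi/2+o(1)$, and we move the contour horizontally in the direction $-\sigma$. The horizontal path leaving $b$ contributes $e^{\sigma b}b^\rho$ times a polynomial in $\log b$. Up to a flat error, the coefficients of this polynomial are symbols (4) with $\zeta=1/b$.

For $K$, use horizontal paths of length $\varepsilon|b|$ from both $0$ and $b$. The path from $0$ contributes symbols (4). The segment joining the two far ends contributes $O(e^{-\delta|b|})$, which is flat.

For $J$, use the whole horizontal ray from $b$. What remains is the integral $H(c,a)$ from $a$ along $|u|=|a|$ to $i|a|$, and then horizontally to infinity in the direction $-\sigma$.

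- If $a^*$ is finite, $H$ is an analytic function of $x$.
- Otherwise $a$ has some level $l_a\le l$. Then $H$ is holomorphic on the upper half of $D_{l_a}$, with derivatives $O(q_{l_a}^{-C})$. It has one-term expansions on the bands $B_k$ with $k>l_a$. On $B_{l_a}$ it equals the integral over the horizontal ray from $a$, which we expand as we did for $b$.

All the error estimates hold with derivatives. ∎

## 5. Leading terms

Fix a chart. A *path* is a curve $(z,v)=e_0+e_1t^{-1/2}$, with $e_0,e_1,s$ fixed and real. Every point of the base lies on a path with $|e_1|\le A$. Along such a path, $|\operatorname{Im}(z,v)|\le A|\kappa|$.

Let $f$ be a $k$-cochain with $k\ge1$. For each $j>k$, interpolate between $f_j$ and $f_{j-1}$ by a smooth cutoff in the *transition zone*
$$\tfrac12\eta\theta_0\le\tfrac\pi2-\theta_j\le\eta\theta_0.$$
After reflection this gives a real smooth function $\tilde f$ on $D_k$. Glue the maps $Z_j$ ($j\ge k$) in the same way. In this section, the levels and gaps in a weight $W$ are computed with this glued map $Z$.

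We shall apply the maximum principle to $\tilde fe^W$ on a path. Each term of its Laplacian contains $\bar\partial\tilde f$, $\bar\partial Z$, or a first derivative of one of them. These are $O(\mathcal E)$, where
$$\mathcal E=\begin{cases}e^{-\delta\theta_0|y_j|}&\text{in the transition zone of }B_j,\\ e^{-\delta|y_{j+1}|}&\text{elsewhere on }U_j,\ j<r,\\ 0&\text{elsewhere on }U_r.\end{cases}$$
The other derivatives of $\tilde f$ and $Z$ are $O(|y_j|^Cq_{j-1}^{-C})$ in the first case and $O(q_j^{-C})$ in the second. They are absorbed by decreasing $\delta$. Note that $\mathcal E^{1/2}=O(e^{-\operatorname{Re}t})$.

If a function $F$ has Laplacian $O(e^{-\operatorname{Re}t})$, then $|F|+Ce^{-\operatorname{Re}t}$ is subharmonic. So the maximum principle holds for $F$, up to a uniform additive constant.

**Lemma 5.** *Let $f$ be a $k$-cochain, $k\ge1$. Then $f_j=O(q_k^{-C})$ on $U_j$ for all $j\ge k$. If $f_k$ is bounded on $B_k$, then all the $f_j$ are bounded.*

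*Proof.* We use downward induction on $k$. For $k=r$, the first assertion is regularity. For $k<r$, it follows from the second assertion at level $k+1$, applied to $q_k^Cf$.

For the second assertion, fix a path. Let $\Omega$ be the part of it in $D_k$ where $\operatorname{Re}t>T$ and $|\theta_k|<\pi/2-\eta|\theta_0|$. Take
$$W=-My_k^{-1/2}-\varepsilon\,y_k\,t^{\eta/2},\qquad M=C'\sup_{\operatorname{Re}t=T}|y_k|^{3/2},$$
with the supremum over points of the path in $D_k$.

On $\Omega$ we have $\operatorname{Re}(y_kt^{\eta/2})\gtrsim|t|^{\eta/2}\operatorname{Re}y_k$. Hence $\tilde fe^W\to0$ at infinity. On the boundary $\operatorname{Re}t=T$, it is uniformly bounded if $C'$ is large. On the lateral boundary, it is bounded by hypothesis.

Each summand $W_i$ of $W$ satisfies $|W_i|\lesssim-|y_k|\operatorname{Re}W_i$. So differentiating $e^W$ costs only factors absorbed by $\mathcal E$, uniformly in $M$ and $\varepsilon$. The maximum principle therefore bounds $\tilde fe^W$ uniformly.

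Let $\varepsilon\to0$. By Lemma 3(6), $M|y_k|^{-1/2}=O(1)$ for $\operatorname{Re}t\ge T'$. Thus $\tilde f$ is bounded. Each $f_j$ differs from $\tilde f$ only by quantities that are small on the bands. ∎

**Lemma 6.** *Let $f$ be a $k$-cochain, $k\ge1$, with $f_k$ flat on $B_k$. If $k<r$, then $f_k$ is flat on $B_{k+1}$. If $k=r$, then $f_r=0$ at all real points with $t$ large.*

*Proof.* By Lemma 5, $\tilde f=O(q_k^N)$ on $D_k$ for every $N$. Fix $T$ so that $\tilde f$ is bounded for $\operatorname{Re}t\ge T$. Put
$$\omega=y_k(1-t^{-1/2}),\qquad\text{so that}\qquad\arg\omega=\theta_k+(1+o(1))\kappa.$$
For $A\ge2$, the region $\operatorname{Re}\omega\ge0$ stays away from the lateral boundary of $D_k$. Also $\operatorname{Re}\omega\le\operatorname{Re}y_k$.

Suppose first that $k=r$. On a given path, choose $\omega_0=2\sup_{\operatorname{Re}t=T}|\omega|$. The holomorphic function $f_re^{M(\omega-\omega_0)}$ tends to zero at infinity in $\{\operatorname{Re}\omega>\omega_0\}$. On the boundary it is bounded independently of $M$. Letting $M\to\infty$ shows that $f_r=0$ on this region. By Lemma 3(6), the region contains all real $t\ge T'$.

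Now suppose $k<r$. Write $\Pi=\Pi_{\alpha(k+1)}$, $\Delta=\Delta_{k+1}$ and $\xi=g_{k+1}-\log\Pi$. By Lemma 3,
$$0\le\arg\xi\le\arg\omega,\qquad\operatorname{Im}\xi\sim\Delta\asymp\theta_0|\Pi\xi|.$$
Take $p\in B_{k+1}$ with $\operatorname{Re}t(p)\ge T'$, lying beyond the transition zone. On a path through $p$, set
$$\xi_0=\operatorname{Re}\xi(p)-10,\qquad W=\varepsilon e^{\xi_0}\,\omega\,\frac{\xi-\xi_0}{\xi},\qquad\Omega=\{\operatorname{Re}\omega>0,\ \operatorname{Re}\xi>\xi_0\}\cap D_k.$$

*The boundary of $\Omega$.* By Lemma 3(6), $\overline\Omega$ does not meet $\operatorname{Re}t=T$. In the upper half of $\overline\Omega$, the factor $(\xi-\xi_0)/\xi$ has modulus at most $1$ and argument in $[0,\pi/2-\arg\xi]$. It follows that $\arg W\in[\pi/2,\pi]$ where $\operatorname{Re}\omega=0$. The same holds where $\operatorname{Re}\xi=\xi_0$, because $\arg\xi\le\arg\omega$. So $\operatorname{Re}W\le0$ on $\partial\Omega$. Moreover $\operatorname{Re}W\le\varepsilon e^{\xi_0}\operatorname{Re}y_k$, so $\tilde fe^W\to0$ at infinity.

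*The Laplacian.* Since $|y_{k+1}|=|y_k\Pi|e^{\operatorname{Re}\xi}$,
$$|W|\asymp\varepsilon|y_{k+1}|\,\frac{|\xi-\xi_0|\,e^{\xi_0-\operatorname{Re}\xi}}{|\Pi\xi|}.\tag{5}$$
Thus $|W|\lesssim\varepsilon|y_{k+1}|$ throughout $\Omega$. On $B_j\cap\Omega$ with $j>k$, the quantity $\operatorname{Im}\xi$ is bounded, so (5) gives $|W|\lesssim\varepsilon\theta_0|y_{k+1}|/\Delta$. Since $\arg W\ge\theta_k$, Lemma 3(3) yields
$$\operatorname{Re}W\le|W|\,(\tfrac\pi2-\theta_k)\lesssim\varepsilon\theta_0|y_{k+1}|\,\frac{\theta_0+\Delta_{k+1}+\dots+\Delta_j}{\Delta}\lesssim\varepsilon\theta_0|y_j|.$$
The factor $e^{\xi_0}$ in the derivatives of $W$ is $O(|y_{k+1}|)$. So for a small $\varepsilon$, independent of $p$, the Laplacian of $\tilde fe^W$ is $O(\mathcal E^{1/2})$. Hence $\tilde fe^W$ is bounded on $\Omega$, uniformly in $p$.

*The value at $p$.* Here $\xi-\xi_0=10+i\operatorname{Im}\xi$ and $\theta_k+\Delta\le\pi/2$. Therefore $p\in\Omega$, and
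$$0\le\arg W\le\theta_k+O(\kappa)+\Delta/9\le\pi/2-\Delta/2.$$
By (5), $\operatorname{Re}W(p)\gtrsim\varepsilon\theta_0|y_{k+1}|$. So $f_k(p)=O(e^{-\delta\theta_0|y_{k+1}|})$, which is flat by (3). ∎

Call a tame function $f$ *bounded* if it is the first member of a $0$-cochain. The last member $\bar f(z)$ of this cochain is its *residue*.

**Theorem 7.** *A tame function either vanishes at all real points with $t$ large, or is a monomial times a bounded function with nonzero residue. For a $0$-cochain $f$, the residue is real, and on each $U_j$,*
$$f_j-\bar f=O(q_1^\delta),\qquad\partial f_j/\partial Y_i=O(q_i^\delta).\tag{6}$$
*Here $Y_i$ denotes the free level $y_i$.*

*Proof.* We first prove a claim: if the last member $f_k$ of a $k$-cochain is null, then $f_k$ is flat on $B_{k+1}$ with all derivatives. For $k=r$, the claim is that $f_r$ vanishes at real points with $t$ large.

This is clear for $k=0$. For $k\ge1$, let $hq_k^\gamma$ be the first term in the expansion of $f_k$. By (H2), $q_k^{-\gamma}f$ followed by $h$ is a $(k-1)$-cochain. Its last member $h$ is null. By induction, $h$ and its derivatives are flat on $B_k$, so this term can be deleted from the expansion. Only finitely many terms have exponent at most a given $N$. Repeating the deletion therefore shows that $f_k$ is flat on $B_k$. Now apply Lemma 6. The same argument applies to all derivatives of the cochain, which proves the claim.

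Now let $f$ be tame and not null. As above, delete the initial null terms of its expansion. Dividing by the first remaining power of $q_r$ gives an $(r-1)$-cochain whose last member is not null. Repeat at levels $r-1,\dots,1$. This yields a monomial $\mu$ and a $0$-cochain $f/\mu$ with nonzero residue.

Finally, let $f$ be any $0$-cochain, with residue $c$. Put $c^\dagger(z)=\overline{c(\bar z)}$. The real cochain $(f-c)(f-c^\dagger)$ is small on $B_1$. By Lemma 5, it is $O(q_1^\delta)$ on every layer. At real points it equals $|f-c|^2$, so $c$ is real. Lemma 5 applied to $q_1^{-\delta}(f-c)$ now gives the first estimate in (6). For the second, note that $f_{i-1}$ does not depend on $Y_i$. Hence $\partial f_i/\partial Y_i$ is small on $B_i$, and Lemma 5 applies again. ∎

From now on we identify tame functions that agree at real points with $t$ large. Boundedness and residues can be read off at those points.

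The bounded functions form a ring closed under the $\partial/\partial z_i$, and these derivatives commute with taking residues. Small monomials are bounded, with residue $0$. If $\bar f$ has no zero, then $1/f$ is bounded: by (6) the $f_j$ stay away from $0$, and geometric series give the expansions.

## 6. Solving an equation

**Proposition 8.** *Write $z=(z',z_n)$, and let $w$ be bounded. Suppose that $\partial\bar w/\partial z_n$ has no zero and that $\bar w(z',h(z'))=0$ for a real analytic $h$. Then $\{w=0\}$ is a chart with small variables $z'$. Tame functions restrict to tame functions, and $k$-cochains restrict to $k$-cochains. Residues are restricted to the graph of $h$.*

*Proof.* **The base.** Glue $w$ across all the bands, obtaining $\tilde w=\bar w(z)+e(u)$ on the whole base. We claim that $e$ and its first derivatives in $(t,z,v)$ are $O(|t|^{-2})$.

On a layer, this follows from (6), applied to $w$ and to its $z$-derivatives. Indeed, the first derivatives of $Y_i$ are $O(|y_i|^2)$, while $\operatorname{Re}y_i\gtrsim|y_i|^{1/2}$. In a transition zone, the additional terms are small. This proves the claim.

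Since $e$ is real at real points, integrating from $\operatorname{Re}u$ to $u$ gives
$$\operatorname{Im}e=O(|t|^{-2}\operatorname{Im}t)=o(\kappa).$$
Let $\phi(z',\cdot)$ be the local inverse of $\bar w(z',\cdot)$ with $\phi(z',0)=h(z')$. Fix $u'=(t,z',v,s)$. For $A'$ large, the map $z_n\mapsto\phi(z',-e(u',z_n))$ is a contraction of the convex set
$$\{|z_n-h(z')|\le|t|^{-1},\ \ |\operatorname{Im}z_n|\le A'|\kappa|\}.$$
Its fixed point $\tilde h(u')$ is real and smooth, with bounded first derivatives. Define the new $\widetilde Z$ by substituting $z_n=\tilde h$.

**The layers.** Decrease $\eta$, so that each new layer $U_k$ with $k<r$ begins beyond the transition zone of $B_{k+1}$. Then $w_k(u',\tilde h)$ vanishes on $U_k$, except on the original band $B_k$, where it is small.

On that band, a disc of radius $|q_k|^\delta$ in $z_n$ stays in the old layer, because $|q_k|^\delta=o(\kappa|y_k|^{-C})$. So $w_k=0$ has a unique solution $h_k$ with $h_k-\tilde h$ small. Define the new $Z_k$ by substituting $h_k$.

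By the estimates above, $\partial w_k/\partial z_n=\partial\bar w/\partial z_n+o(1)$, whether $v$ or $Y$ is held fixed. Also $w_k-w_{k-1}$ is small on $B_k$ with all derivatives. Implicit differentiation therefore gives (H1). It also shows that regular functions restrict to regular functions.

**The expansions.** We show by induction on $k$ that elements of $\mathcal T_k$ restrict to elements of the new $\mathcal T_k$. This is clear for $k=0$. Write the solution on $U_k$ locally as $z_n=H_k(Y,z')$. Put $\zeta=H_k-H_{k-1}$, which is small on $B_k$. For $f\in\mathcal T_k$, Taylor's formula gives
$$f\big|_{z_n=H_k}\sim\sum_{\gamma,m}\frac{\zeta^m}{m!}\,\frac{\partial^m(f_\gamma q_k^\gamma)}{\partial z_n^m}\bigg|_{z_n=H_{k-1}},\tag{7}$$
since the terms involving $\bar\partial$ are flat. By (H2) and induction, each derivative on the right is $q_k^\gamma$ times an element of the new $\mathcal T_{k-1}$.

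Take $f=w_k$, so that the left side is $0$. On the right, the term with $(\gamma,m)=(0,0)$ vanishes. The term with $(\gamma,m)=(0,1)$ has the invertible coefficient $\partial w_{k-1}/\partial z_n$. Formal iteration therefore solves the equation by a series $\sum_{\gamma>0}\zeta_\gamma q_k^\gamma$, with finitely many exponents below any bound.

The truncations of this series solve $w_k=0$ up to arbitrarily high powers of $q_k$, with derivatives. So the series is an expansion of $\zeta$. Substituting it in (7) gives an expansion of the restriction of any $f$, whose first term is the restriction of the first term of $f$. Hence cochains and (H2) are preserved. ∎

We may also adjoin new small variables ranging over any bounded box. Together with Proposition 8, this gives two further operations.

- **Coordinate changes.** Bounded functions whose residues form local coordinates at $0$ may be taken as new variables.
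- **Blow-ups.** Given a set $I$ of variables, a small monomial $\rho$ and $c\in\mathbb R^I$, impose $z_i=\rho\,(c_i+z_i')$ for $i\in I$, and eliminate these $z_i$.

Let $E=\sum e_j\partial_j$ be a derivation with bounded coefficients, where $\partial_j=\partial/\partial z_j$. After a blow-up, the chain rule gives
$$\rho E=\sum_{j\in I}\big(e_j-(c_j+z'_j)E\rho\big)\partial_j'+\sum_{j\notin I}\rho e_j\partial_j'.\tag{8}$$
So $\rho E$ again has bounded coefficients, and it acts on residues as $\sum_{j\in I}\bar e_j\partial'_j$.

## 7. Reducing the order of vanishing

We work near $z=0$ and shrink boxes as needed. A ring of bounded functions is *admissible* if:

- it contains the constants, the coordinates and the small monomials;
- it is closed under the $\partial_j$ and under inverting elements with $\bar f(0)\ne0$.

Consider the following game. A position consists of a chart, an admissible ring $\mathcal A$, and a nonempty finite family of pairs $(f_i,d_i)$ with $f_i\in\mathcal A$ and $d_i\in\mathbb Q_{>0}$.

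- **We** choose coordinates from $\mathcal A$, a set $I$ of them, and $\rho_0$, which is either $0$ or a small monomial. The move must be *permissible*: for every small monomial $\rho\succeq\rho_0$ and every $c\in\mathbb R^I$, all $f_i/\rho^{d_i}$ are bounded after the blow-up $(I,\rho,c)$.
- **The opponent** chooses such $\rho$ and $c$, subject to $c\ne0$ unless $\rho=\rho_0$. We blow up and replace each $f_i$ by $f_i/\rho^{d_i}$. The opponent then supplies an admissible ring containing $\mathcal A$ and the new $f_i$.

We win when $\operatorname{ord}_0\bar f_i<d_i$ for some $i$, or when the opponent has no legal reply. Only real points enter these rules, so we may identify charts having the same real points.

**Lemma 9.** *We have a strategy that wins in finitely many moves.*

*Proof.* We use induction on the number $n$ of small variables. If all $f_i=0$, play $(\emptyset,0)$, to which there is no legal reply.

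Otherwise, suppose all the residues vanish. Let $\mu_i$ be the monomial that Theorem 7 attaches to each nonzero $f_i$, and play $(\emptyset,\max\mu_i^{1/d_i})$. After this move some residue is nonzero. This settles the case $n=0$.

Put $\tau=\min_i(\operatorname{ord}_0\bar f_i)/d_i$. If $\tau<1$, we have won.

**Case $\tau=1$.** After renumbering and a linear change of coordinates, $\bar f_1$ has order $d_1$ and $D^{d_1}\bar f_1(0)\ne0$, where $D=\partial_1$. Let $P$ be the product of the monomials $\rho$ played from now on, initially $1$. Put $E=PD$ and
$$f_{ij}=D^jf_i/P^{\,d_i-j},\qquad0\le j\le\lceil d_i\rceil,$$
where $f_i$ denotes the function at the start of this case. The current functions of the game are the $f_{i0}$. We have
$$f_{i,j+1}=Ef_{ij}+(d_i-j)(DP)f_{ij}.\tag{9}$$
By (8), the coefficients of $E$ lie in the current ring. Since $DP$ has residue $0$, all the $f_{ij}$ lie in that ring and $\bar f_{ij}=\bar E^j\bar f_{i0}$.

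Take $w=f_{1,d_1-1}$ as the first coordinate. By (9), $\overline{Ew}(0)\ne0$. On the hypersurface $w=0$, consider the game with the restricted ring and the pairs $(f_{ij},d_i-j)$ for $j<d_i$. Follow a winning strategy for that game, which exists by induction. Lift its coordinates to the current ring, and lift each move $(I,\rho_0)$ to $(I\cup\{w\},\rho_0)$.

*The lifted move is permissible.* Blow up with $w=\rho w'$, letting $w'$ range over an interval containing $0$ and any given value $c_w$. Fix $i$ and put $f'_{ij}=f_{ij}/\rho^{d_i-j}$. The last of these functions is bounded, and all of them are bounded on $w'=0$.

Suppose they are not all bounded. By Theorem 7, there is a small monomial $\mu$ such that all $\mu f'_{ij}$ are bounded, with residues $R_j$ not all zero. Since the $f_{ij}$ are bounded, $\mu\succeq\rho^{d_i}$. Hence
$$\rho\,E\mu/\mu=d_i\,(\rho/\mu^{1/d_i})\,E(\mu^{1/d_i})$$
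is bounded with residue $0$. So (9) gives $R_{j+1}=\overline{\rho E}\,R_j$. By (8), the vector field $\overline{\rho E}$ is transverse to $w'=0$. The last $R_j$ is zero, and every $R_j$ vanishes on $w'=0$. Downward induction on $j$ and analyticity give $R_j=0$ for all $j$, a contradiction.

*The lifted strategy wins.* If the opponent chooses $c_w\ne0$, then $\bar f_{1,d_1-1}(0)\neq0$ in the new chart. So $\operatorname{ord}_0\bar f_{10}<d_1$, and we win. If $c_w=0$, the reply is legal in the game on the hypersurface, which then continues.

Eventually that game is won. If it is won because there is no legal reply, then the opponent must choose $c_w\ne0$. Otherwise some $\bar f_{ij}=\bar E^j\bar f_{i0}$ has order less than $d_i-j$ on the hypersurface. Then $\operatorname{ord}_0\bar f_{i0}<d_i$.

**Case $\tau>1$.** Follow the strategy just constructed for the pairs $(f_i,\tau d_i)$. Its moves are also permissible for the pairs $(f_i,d_i)$. After each reply $(\rho,c)$, insert the move $(\emptyset,\rho^{\tau-1})$, so that both games again have the same functions. When the auxiliary game is won, either we have won too or $\tau$ has decreased. Since $\tau$ lies in the discrete set $\bigcup_id_i^{-1}\mathbb N$, the process terminates. ∎

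## 8. Proof of Theorem 2

New free levels may be needed, and adjoining one changes the scale. We therefore record our constructions at the point itself.

Consider germs at $(Y^*,z^*)$ of internal real analytic functions. Call a germ *bounded* if all its $z$-derivatives of standard order are finite at the point. Its *residue* is the standard part of its Taylor series in $z$.

For tame functions, these notions agree with the earlier ones. Indeed, (6) shows that a bounded tame function has a bounded germ with the same residue. Conversely, suppose $f=\mu g$ with $\mu\succ1$ and $\bar g\ne0$. If the germ of $f$ were bounded, all derivatives of $g=\mu^{-1}f$ would be infinitesimal at the point, which is impossible. Likewise, a nonzero tame function has a nonzero germ.

A *germ chart* consists of a list of levels, small variables $z$, and a ring $R$ of germs. We start from the ring generated by the constants, the monomials, the variables $x$ and the functions defining $V$. We allow finitely many operations of three kinds:

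1. Adjoin a free level of a new order of magnitude, together with its monomials.
2. Adjoin a small variable with any infinitesimal value.
3. Restrict to $w=0$ and eliminate $z_n$. Here $w\in R$ must be bounded, vanish at the point, and satisfy $\partial_n\bar w(0)\ne0$.

At each stage, we close $R$ under the $\partial_j$ and under inverting bounded germs with $\bar f(0)\neq0$.

*Every germ chart is the germ of a chart, and $R$ consists of germs of tame functions.* To see this, perform all the adjunctions first and choose a scale for the final list of levels. Then apply Proposition 4, and apply Proposition 8 once for each restriction. The point lies on each new chart, because $w$ is strictly monotone in the real variable $z_n$.

Choose a germ chart with the least possible number $n$ of small variables.

*In any germ chart with $n$ variables, each $z_i^*$ is a monomial times a finite, non-infinitesimal number.* If $z_i^*=0$, we could restrict to $z_i=0$. If $\log|z_i^*|$ were not a real combination of the levels plus a finite number, we could adjoin a level so that $z_i^*=\pm\mu^*$ for a small monomial $\mu$. We could then restrict to $z_i=\pm\mu$. Either step would contradict the minimality of $n$.

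*Every $f\in R$ that vanishes at the point is zero.* Suppose not. After dividing by a monomial, $f$ is bounded. Play the game with the single pair $(f,1)$, taking as admissible ring the bounded elements of the current $R$.

The point supplies the opponent's replies. Given a move $(I,\rho_0)$, let $\rho$ be the largest of $\rho_0$ and the monomials of the $z_i^*$ for $i\in I$. Let $c_i$ be the standard part of $z_i^*/\rho^*$. This is a legal reply, unless the move is $(\emptyset,0)$. That move is not permissible, because $f\ne0$.

Each coordinate change and each blow-up is a local diffeomorphism at the point and produces a germ chart with $n$ variables. So the transform of $f$ remains nonzero and still vanishes at the point. By Lemma 9, some transform has a residue of order $0$. Its value at the point is then nonzero, a contradiction.

In particular, the functions defining $V$ are zero on a chart realizing this germ chart. They therefore vanish at all its real points with $t>T$, with $(z,v)$ in a small box, and with $s$ arbitrary. These points form a connected standard set. Its image under the continuous map $X$ is a connected set $C\subset V$, and $X^*\in{}^*C$.

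This proves (∗), and hence Theorems 2 and 1. ∎

## References

- **[CCMRS]** R. Cluckers, G. Comte, D. J. Miller, J.-P. Rolin, T. Servi, *Integration of oscillatory and subanalytic functions*, Duke Math. J. 167 (2018).
- **[CCRS]** R. Cluckers, G. Comte, J.-P. Rolin, T. Servi, *Mellin transforms of power-constructible functions*, arXiv:2304.04538.
- **[CCS]** R. Cluckers, G. Comte, T. Servi, *Parametric Fourier and Mellin transforms of power-constructible functions*, arXiv:2308.15958.
- **[CHH]** J. Commelin, P. Habegger, A. Huber, *Exponential periods and o-minimality*, arXiv:2007.08280.
- **[CLR]** G. Comte, J.-M. Lion, J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. 44 (2000).
- **[CM]** R. Cluckers, D. J. Miller, *Stability under integration of sums of products of real globally subanalytic functions and their logarithms*, Duke Math. J. 156 (2011).
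- **[DGS]** M. R. Douglas, T. W. Grimm, L. Schlechter, *The tameness of quantum field theory, Part I: Amplitudes*, arXiv:2210.10057.
- **[DS]** L. van den Dries, P. Speissegger, *The field of reals with multisummable series and the exponential function*, Proc. London Math. Soc. 81 (2000).
- **[Ec]** J. Écalle, *Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac*, Hermann, 1992.
- **[Il]** Yu. S. Ilyashenko, *Finiteness theorems for limit cycles*, Transl. Math. Monographs 94, AMS, 1991.
- **[KR]** T. Kaiser, J. Ruppert, *Asymptotics of parameterized exponential integrals given by Brownian motion on globally subanalytic sets*, arXiv:1710.07085.
- **[Li]** J.-M. Lion, *Finitude simple et structures o-minimales*, J. Symbolic Logic 67 (2002), 1616–1622.
- **[LR]** J.-M. Lion, J.-P. Rolin, *Théorème de préparation pour les fonctions logarithmico-exponentielles*, Ann. Inst. Fourier 47 (1997).
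- **[OAI]** OpenAI, *Uniform bounds for planar polynomial limit cycles*, preprint, 2026.
- **[Sp]** P. Speissegger, *The Pfaffian closure of an o-minimal structure*, J. reine angew. Math. 508 (1999).
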